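\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Zen}{\mathrm{Z}}
\newcommand{\Rad}{\mathrm{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\begin{document}

\title[Pro-$p$ groups with finite NAC]{Pro-$p$ groups covered by the conjugates of finitely many abelian subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

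\begin{abstract}
We determine, up to finite index and modulo the centre, all pro-$p$ groups that are covered by the conjugates of finitely many abelian subgroups. They are the finite products of groups $\PGL_1(D)$, where $D$ is a division algebra over a local field whose characteristic does not divide the degree of $D$. The main tool is a new criterion for linearity in characteristic $p$.
\end{abstract}

\maketitle

\section{Introduction}

A compact connected Lie group is the union of the conjugates of a torus, whereas no finite group is the union of the conjugates of a proper subgroup. For profinite groups it is therefore natural to allow finitely many conjugacy classes of subgroups. Following Barnea, Camina, Ershov and Lewis \cite{BCEL}, we say that a profinite group has \emph{finite NAC} (respectively, \emph{finite NCC}) if it is covered by the conjugates of finitely many abelian (respectively, procyclic) subgroups.

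The basic examples come from division algebras. If $D$ is a central division algebra over a $p$-adic field $F$, then the compact group $\PGL_1(D)=D^\times/F^\times$ has finite NAC. This is contained in work of Jaikin-Zapirain and of B\"oge, Jarden and Lubotzky \cite{BJL}; see the discussion in \cite{BCEL}. For procyclic subgroups there is a converse: by \cite{BCEL}, an infinite pro-$p$ group with finite NCC is procyclic, prodihedral, or open in $\PGL_1(D)$ for the quaternion division algebra $D$ over $\Q_p$. The proof first shows that the group is $p$-adic analytic, and then uses Lie theory.

For abelian subgroups no such converse was known, as far as we are aware. The same route is not available, because division algebras over $\F_p((s))$ give groups with finite NAC which are not $p$-adic analytic. One has to recover a field of positive characteristic from the covering property alone. We do this in the present paper.

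Let $F$ be a non-archimedean local field of residue characteristic $p$. We call a central division $F$-algebra \emph{admissible} if its degree is at least $2$ and is non-zero in $F$. An \emph{admissible product} is a group $\PGL_1(D_1)\times\dots\times\PGL_1(D_k)$, where $k\geq0$ and the $D_i$ are admissible, possibly over different fields.

\begin{theorem}\label{t:main}
Every pro-$p$ group with finite NAC has an open subgroup $H$ such that $H/\Zen(H)$ is isomorphic to an open subgroup of an admissible product. Conversely, every open subgroup of an admissible product has finite NAC.
\end{theorem}

The prime $p$ is arbitrary, and finite generation is not assumed. The centre has to be factored out, since finite NAC is preserved by direct products with abelian groups. We do not decide here whether $H$ can always be chosen to split over its centre.

\begin{cor}\label{c:iff}
Let $G$ be a pro-$p$ group in which no non-trivial element has an open centralizer. Then $G$ has an open subgroup with finite NAC if, and only if, $G$ is commensurable with an admissible product.
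\end{cor}

A conjecture of Neumann and Praeger (see \cite{Praeger}) concerns subgroups whose conjugates cover a normal subgroup of given index. We obtain a profinite statement of this kind for abelian subgroups.

\begin{cor}\label{c:NP}
Let $T$ be a closed abelian subgroup of a profinite group. If the conjugates of $T$ cover an open pro-$p$ subgroup, then $T$ is open.
\end{cor}

The field is produced by the next theorem. Recall that an infinite profinite group is \emph{just infinite} if its non-trivial closed normal subgroups are open, and \emph{hereditarily just infinite} if all its open subgroups are just infinite. By a \emph{module} we mean a finitely generated profinite $\F_p[[G]]$-module. Let $\beta\colon U\times V\to W$ be a continuous $G$-equivariant bilinear map of modules. We call $\beta$ \emph{non-degenerate} if there are no open submodules $U'\subseteq U$ and $V'\subseteq V$ such that $\beta(U',V')$ is fixed pointwise by an open subgroup of $G$.

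Once an element $x\in G$ is chosen, the ring $\cO=\F_p[[u]]$ acts on every module through $u=x-1$. The ring $\F_p[[u_1,u_2]]$ then acts on bilinear maps, with $u_i$ acting as $u$ on the $i$-th argument.

\begin{theorem}\label{t:linear}
Let $G$ be a hereditarily just infinite pro-$p$ group, and let $\beta\colon U\times V\to W$ be non-degenerate. Suppose that, for some $x\in G$ of infinite order,
\begin{itemize}
\item[(i)] $uU$, $uV$ and $uW$ are free $\cO$-modules of finite rank;
\item[(ii)] $f\beta=0$ for some non-zero $f\in\F_p[[u_1,u_2]]$.
\end{itemize}
Then $G$ is isomorphic to a closed subgroup of $\GL_n(\F_p((s)))$ for some $n$.
\end{theorem}

In our application $\beta$ is a limit of commutator maps, and (ii) comes from a large abelian subgroup. Once linearity is known, Pink's structure theorem \cite{Pink} identifies the group.

\section{Covers}

Subgroups of profinite groups are closed and homomorphisms are continuous, unless stated otherwise. For $T\leq G$ let $X(T)$ denote the union of the conjugates of $T$; this is a closed set. Finite NAC passes to quotients and to open subgroups.

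If finitely many closed sets cover $G$, then those with empty interior may be omitted. So a group with finite NAC has a \emph{cover}, by which we mean a list of abelian subgroups $T_1,\dots,T_m$ such that $G=\bigcup_iX(T_i)$ and every $X(T_i)$ has non-empty interior. Given a cover, we let $\mu>0$ be the least Haar measure of the sets $X(T_i)$, and we put $c=\lfloor\log_p(1/\mu)\rfloor$.

\subsection{Counting fixed points}

\begin{lemma}\label{l:fix}
Let $T\leq G$, and let $N$ and $L$ be open normal subgroups of $G$. Suppose that $X(T)\cap N$ has measure at least $\nu>0$ for the normalized Haar measure of $N$. Then some $y\in T\cap N$ fixes at most $|G:TN|/\nu$ points of $G/TL$.
\end{lemma}

\begin{proof}
The number of fixed points is a class function. Its average over $N$ is the number of $N$-orbits, which is at most $|G:TN|$.
\end{proof}

\begin{lemma}\label{l:prod}
Let $G$ be a pro-$p$ group with a cover $T_1,\dots,T_m$. Suppose that a quotient of $G$ has an open normal subgroup $N=B_1\times\dots\times B_k$, where the $B_j$ are non-abelian and are permuted by conjugation. Then $k\leq 2^cm$.
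\end{lemma}

\begin{proof}
We work in the quotient, where the sets $X(T_i)$ still have measure at least $\mu$. Factoring out $\prod_j(L\cap B_j)$ for a small open normal subgroup $L$, we may assume that the group is finite.

Let $T=T_i$. For each orbit $O$ of $T$ on the factors, let $N_O$ be the product of the factors in $O$, and let $T_O$ be the projection of $T\cap N$ to $N_O$. Then $T_O$ is abelian, so it is proper in $N_O$. Put $T^*=T\prod_OT_O$. The set $NT^*/T^*$ is the product of the $T^*$-sets $N_O/T_O$. An element of $T^*$ fixes the base point of each of these, and hence at least $p$ of its points. By Lemma~\ref{l:fix} applied to $T^*$, there are at most $c$ orbits $O$.

For $1\leq j\leq k$ choose an element of $N$ with exactly $j$ non-trivial coordinates. An abelian subgroup containing it preserves its support. So $j$ is a sum of orbit lengths of some $T_i$, and there are at most $2^cm$ such sums.
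\end{proof}

\subsection{Linear groups}

\begin{prop}\label{p:linear}
\textup{(a)} Open subgroups of admissible products have finite NAC.

\textup{(b)} Let $G$ be a hereditarily just infinite pro-$p$ group with finite NAC which is linear over a local field and is not virtually abelian. Then $G$ is commensurable with $\PGL_1(D)$ for an admissible $D$.
\end{prop}

\begin{proof}
A local field $F$ has finitely many separable extensions of degree $d$ if, and only if, $d\neq0$ in $F$. In that case all extensions of degree $d$ are separable.

(a) Every element of an admissible $D$ lies in a maximal subfield. By the Skolem--Noether theorem these subfields form finitely many conjugacy classes.

(b) By \cite[Cor.~0.5]{Pink}, there are normal subgroups $G_3\leq G_2\leq G_1$ of $G$ such that $G_1$ is open, $G_1/G_2$ is abelian, $G_3$ is soluble, and $G_2/G_3$ is the quotient by a finite central subgroup of a compact open subgroup of a simply connected semisimple group over a local field. In our case $G_3=1$ and $G_2$ is open. As $G$ is hereditarily just infinite, there is only one simple factor. Thus an open subgroup $\Delta$ of $G$ is open in $\mathbf G(F)$, where $\mathbf G$ is simply connected and absolutely almost simple over a local field $F$.

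Regular semisimple elements are dense in $\Delta$. Hence each member of a cover of $\Delta$ contains one, and so lies in a maximal torus. It follows that $\Delta$ has no non-trivial unipotent elements. Therefore $\mathbf G$ is anisotropic, and $\mathbf G(F)=\SL_1(D)$ for a division algebra $D$ of degree $d\geq2$ (see \cite{BT}).

Every separable extension of $F$ of degree $d$ embeds in $D$, and is then generated by a regular element of $\Delta$. So there are only finitely many such extensions, and $D$ is admissible. Finally, $\SL_1(D)\to\PGL_1(D)$ has finite kernel and cokernel, since $d\neq0$ in $F$.
\end{proof}

\section{A linearity criterion}

In this section we keep the hypotheses of Theorem~\ref{t:linear}. Put $F=\F_p((s))$ and $\cR=\F_p[[s,u]][1/s]$.

\subsection{Finite functionals}
For a profinite $\cO$-module $M$, let $M^*$ be the $F$-space of continuous additive maps $M\to F$. It is an $\cR$-module, with $u$ acting by precomposition. The group $G$ acts on $U^*$ on the right, by $\lambda g=\lambda\circ g$.

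Call $\lambda\in U^*$ \emph{finite} if it is killed by a non-zero element of $\cR$. By Weierstrass preparation it is then killed by a distinguished polynomial in $u$. So $\lambda F[x]$ has finite dimension, and the eigenvalues of $x$ on it lie in the group $1+\mathfrak m$ of principal units of an algebraic closure $\bar F$. This group is torsion-free. We also note:
\begin{equation}\label{e:ker}
\text{if $P\in F[u]$ and $P(0)\neq0$, then $\dim_F\ker(P\mid U^*)<\infty$.}
\end{equation}
Indeed, an element of this kernel is determined by its restriction to $uU$. That restriction is determined by its values on the elements $u^ie_j$ with $i<\deg P$, where $(e_j)$ is an $\cO$-basis of $uU$.

A bi-additive map $b\colon U\times V\to F$ has \emph{finite rank} if the maps $b(\cdot,v)$ span a space of finite dimension over $F$. This condition is symmetric in the two arguments.

\begin{lemma}\label{l:eigen}
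If $\phi\in W^*$ satisfies $\phi x=(1+s)\phi$, then $b=\phi\circ\beta$ has finite rank.
\end{lemma}

\begin{proof}
The map $b$ is killed by $f$ and by $(1+u_1)(1+u_2)-(1+s)$. Eliminating $u_2$ is an invertible change of variables, so $b$ is killed by a non-zero element of $\F_p[[s,u_1]]$. Hence it is killed by a polynomial $u_1^eP(u_1)$ over $F$ with $P(0)\neq0$. Write $b=b'+b''$, where $b'$ and $b''$ lie in $F[u_1]b$ and are killed by $P(u_1)$ and by $u_1^e$, respectively. Then $b''$ is also killed by $(u_2-s)^e$. By \eqref{e:ker} and its analogue for $V$, both summands have finite rank.
\end{proof}

The next lemma is a variant of Kronecker's theorem on Hankel matrices of finite rank.

\begin{lemma}\label{l:kron}
There is an open submodule $V_0$ of $V$ with the following property. If $\psi\in W^*$ and $\psi\circ\beta$ has finite rank, then $\lambda_v=\psi\circ\beta(\cdot,v)$ is finite for every $v\in V_0$.
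\end{lemma}

\begin{proof}
Write $f=u_2^af_1$ with $f_1(u_1,0)\neq0$. Weierstrass preparation applied to $f_1$ gives $e\geq 0$ and $c_i\in\cO$ such that
\[
\beta(u^ew,v)=\sum_{i<e}\beta(u^iw,c_iv)\qquad(w\in U,\ v\in u^aV).
\]
Let $L$ be the span of the $\lambda_v$ with $v\in u^aV$. Then $\sum_{i<e}u^iL$ has finite dimension and is stable under $u$. So $\lambda_v$ is finite for all $v\in u^aV$.

Next consider the group $V^x$ of fixed points of $x$. For $v\in V^x$ the map $\beta(\cdot,v)$ commutes with $x$. Its restriction $\beta_v$ therefore lies in $\operatorname{Hom}_{\cO}(uU,uW)$, a free $\cO$-module of finite rank. Choose an open subgroup $V_1$ of $V^x$ for which the $\cO$-span $\cH$ of $\{\beta_v:v\in V_1\}$ has least rank. This choice does not depend on $\psi$.

We claim that the finitely generated $\cR$-submodule of $(uU)^*$ spanned by $\psi\circ\cH$ is a torsion module. If not, it has a non-zero $\cR$-linear map $\theta$ to $\cR$. The elements $\theta(\psi\circ\beta_v)$ with $v\in V_1$ span an $F$-space of finite dimension, and this space meets $u^n\cR$ trivially for some $n$. The elements $v\in V_1$ with $\beta_v\in u^n\cH$ form an open subgroup, and they satisfy $\theta(\psi\circ\beta_v)=0$. By the choice of $V_1$, the corresponding $\beta_v$ span a submodule of full rank in $\cH$. As $\cR$ is a domain, we get $\theta=0$, a contradiction.

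Thus for $v\in V_1$ some non-zero $r\in\cR$ kills the restriction of $\lambda_v$ to $uU$. Then $ur$ kills $\lambda_v$, so $\lambda_v$ is finite. Finally, $V_1+u^aV$ is open in $V$, because $V/(V^x+uV)\simeq uV/u^2V$ and $uV$ is finitely generated over $\cO$. Let $V_0$ be an open submodule contained in it.
\end{proof}

\begin{lemma}\label{l:orbit}
Let $\lambda\in U^*$ be such that $\lambda g$ is finite for all $g\in G$. Then either $\lambda$ has an open stabilizer, or $G$ is linear over $F$.
\end{lemma}

\begin{proof}
The sets $\{g:\dim\lambda gF[x]\leq d\}$ are closed, being defined by the vanishing of determinants, and they cover $G$. By Baire's theorem one of them contains a coset $g_0H$ of an open subgroup $H$. Replace $\lambda$ by $\lambda g_0$. Choose a power $q\geq d$ of $p$ such that $z=x^q$ lies in $H$. Over $\bar F$, each element of $\lambda H$ is now a sum of at most $d$ eigenvectors of $z$, with eigenvalues in $1+\mathfrak m$. The same holds for every $H$-conjugate of $z$.

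Let $K_0$ be the abstract group generated by these conjugates. Its closure $K$ is open, since $H$ is just infinite. If $z$ fixes $\lambda H$ pointwise, then so does $K$, and we are done. Otherwise we replace $\lambda$ by an element of $\lambda H$ and assume that $\lambda z\neq\lambda$.

Let $z'$ be an $H$-conjugate of $z$. We claim that at most $d$ eigenvalues of $z'$ occur in the whole set $\lambda K_0$. Suppose that $a_0,\dots,a_d$ are distinct and all occur. By concatenating words we find conjugates $z_1,\dots,z_k$ of $z$ such that each $a_i$ occurs in some value of the function
\[
\Z^k\ni(n_1,\dots,n_k)\longmapsto\lambda z_1^{n_1}\cdots z_k^{n_k}.
\]
Each $z_j$ is diagonalizable on the $\bar F$-span of $\lambda H$. So this function is a finite sum of fixed vectors multiplied by characters $\Z^k\to1+\mathfrak m$. Its $a_i$-component therefore has a non-zero coordinate which is a linear combination of such characters. These characters are linearly independent and form a torsion-free abelian group, so they span an integral domain. Hence there is a point of $\Z^k$ at which all $d+1$ components are non-zero. This contradiction proves the claim.

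By continuity the claim holds for $\lambda K$. Let $\cM$ be the $F$-span of $\lambda K$. Then $\cM(z'-1)$ has finite dimension, by \eqref{e:ker}. The pro-$p$ group $K$ is finitely generated, so it is generated by finitely many conjugates $z_1=z,z_2,\dots,z_l$ of $z$. The finite-dimensional space $\sum_i\cM(z_i-1)$ is stable under each $z_i$, and hence affords a continuous representation of $K$. Its image is infinite, because $z$ has an eigenvalue different from $1$. The induced representation of the just infinite group $G$ is faithful.
\end{proof}

\subsection{Proof of Theorem~\ref{t:linear}}
\begin{proof}
Let $\ell_1,\dots,\ell_r\colon uW\to\cO$ be the coordinates with respect to a basis. Define $\phi_j\in W^*$ by substituting $s$ for $u$ in $\ell_j(uw)$. Then $\phi_jx=(1+s)\phi_j$, so $\phi_j\circ\beta$ has finite rank by Lemma~\ref{l:eigen}. By equivariance, so has $\phi_jg\circ\beta$ for every $g\in G$.

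Let $v\in V_0$ and $\lambda=\phi_j\circ\beta(\cdot,v)$. Then $\lambda g=\phi_jg\circ\beta(\cdot,g^{-1}v)$ is finite for all $g$, by Lemma~\ref{l:kron}. Suppose that $G$ is not linear over $F$. By Lemma~\ref{l:orbit} all these $\lambda$ have open stabilizers. They span a space of finite dimension, so they are fixed by a single open normal subgroup $H$. They therefore vanish on the open submodule $U'=[U,H]$. This means that $x$ fixes the $G$-invariant set $\beta(U',V_0)$ pointwise. So does the normal closure of $x$, which is open. This contradicts non-degeneracy.
\end{proof}

\section{Modules attached to a cover}

Until Subsection~\ref{ss:hji}, $G$ is a just infinite pro-$p$ group with a cover $T_1,\dots,T_m$, and $G$ is not $p$-adic analytic. Note that $G$ is finitely generated, say by $d$ elements, and that it acts faithfully on every infinite module. Let $I$ be the augmentation ideal of $\F_p[[G]]$.

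We use the Zassenhaus filtration $G_n=\prod_{ip^k\geq n}\gamma_i(G)^{p^k}$. It satisfies $[G_i,G_j]\leq G_{i+j}$ and $G_i^p\leq G_{pi}$. By Lazard's theorem, $G_n\neq G_{n+1}$ for all $n$ (see \cite[Ch.~11]{DDMS}). Since $G_n=\gamma_n(G)G_{n+1}$ whenever $p\nmid n$, it follows that $\gamma_n(G)\not\leq G_{n+1}$ for all $n$. Hence
\begin{equation}\label{e:loewy}
I^{r-1}(G_n/G_{n+r})\neq0\qquad(1\leq r\leq n).
\end{equation}

\subsection{A class of modules}
For $S\subseteq\{1,\dots,m\}$, let $\cC_S$ be the class of modules $M$ with the following properties.
\begin{itemize}
\item[(C1)] For each $i\leq m$ there is $x\in T_i$ such that $M/M^{T_i}$ is generated by $c$ elements over $\F_p[[x-1]]$.
\item[(C2)] Every element of $M$ is fixed by a conjugate of some $T_i$ with $i\in S$.
\end{itemize}
We write $\cC$ for this class when $S=\{1,\dots,m\}$. Each $\cC_S$ is closed under quotients and under finitely generated submodules, since $\cO$ is a principal ideal domain. By compactness, $M$ lies in $\cC_S$ as soon as all the finite modules $M/I^rM$ do.

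\begin{lemma}\label{l:class}
\textup{(a)} If $L\leq K$ are open normal subgroups of $G$ and $A=K/L$ is elementary abelian, then $A\in\cC$.

\textup{(b)} If $M\in\cC$, then $IM$ is generated by $cd$ elements.
\end{lemma}

\begin{proof}
(a) Property (C2) is clear. Let $T=T_i$. By Lemma~\ref{l:fix}, some $x\in T$ fixes at most $1/\mu$ points of $G/TL$. The subset $KT/TL$ is isomorphic, as a $T$-set, to $A/A_0$, where $A_0=(K\cap TL)/L\subseteq A^T$. So $x$ has at most $c$ Jordan blocks on $A/A_0$, which gives (C1).

(b) We have $IM=\sum_j(g_j-1)M$ for generators $g_1,\dots,g_d$ of $G$. Each $g_j$ lies in a conjugate $T$ of some $T_i$, and $(g_j-1)M$ is a quotient of the $T$-module $M/M^T$.
\end{proof}

We shall take limits as follows. Let $(M_n)$ be a sequence of modules, all presented as quotients of one free module of finite rank. After passing to a subsequence, $M_n/I^rM_n$ is eventually constant for each $r$. The inverse limit $M$ of these eventual values satisfies $M/I^rM=M_n/I^rM_n$ for large $n$. If all $M_n$ lie in $\cC_S$, then so does $M$. After passing to a further subsequence, we may also take limits of chosen elements, and of bilinear maps compatible with the $I$-adic filtrations.

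By \eqref{e:loewy}, $G_n/G_{2n}$ has a cyclic submodule which is not killed by $I^{n-1}$. A limit of these submodules is an infinite module in $\cC$.

\subsection{A bilinear map}

\begin{prop}\label{p:beta}
There are modules $U,V,W\in\cC$, with $U$ infinite, and a non-degenerate map $\beta\colon U\times V\to W$.
\end{prop}

\begin{proof}
Choose $S$ minimal such that $\cC_S$ contains an infinite module $M$. Fix $i\in S$, put $T=T_i$, and take $x\in T$ as in (C1). Then $uM$ is finitely generated over $\cO$. The element $x$ has infinite order: otherwise $T$ would fix an open submodule of $M$, and would be trivial.

Keeping $x$ fixed, we now choose $M$, among the infinite modules in $\cC_S$ with $uM$ finitely generated over $\cO$, so that the rank $r$ of $uM$ is least. Put $M_j=I^jM$.

Let $q$ be a power of $p$. The element $u^q=x^q-1$ does not kill $M_1$. So there is a largest integer $h$ such that $u^qM_j\subseteq M_{j+h}$ for all $j\geq1$, and $h\geq q$. Choose $a\geq1$ with $u^qM_a\not\subseteq M_{a+h+1}$. Let $N$ be the normal closure of $x^q$. It is open, and $(g-1)M_j\subseteq M_{j+h}$ for all $g\in N$ and $j\geq1$. Put
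\[
U_q=M_a,\qquad V_q=N/\Phi(N),\qquad W_q=M_{a+h}.
\]
The rule $(w,g)\mapsto(g-1)w$ defines an equivariant bilinear map $\beta_q\colon U_q\times V_q\to W_q/I^hW_q$. It sends $I^jU_q\times I^kV_q$ into the image of $I^{j+k}W_q$. This follows by induction on $k$ from the identity
\[
\beta_q(w,(g-1)v)=(g-1)\beta_q(g^{-1}w,v)+\beta_q((g^{-1}-1)w,v).
\]

The module $V_q$ is generated by the class of $x^q$, while $U_q$ and $W_q$ are generated by $cd$ elements. Let $\beta\colon U\times V\to W$ be a limit as $q\to\infty$, and let $y\in V$ be the limit of the classes of $x^q$. Then $V\in\cC$, and $U$ and $W$ are infinite modules in $\cC_S$. The map $Y=\beta(\cdot,y)$ commutes with $x$, and it is non-zero by the choice of $a$.

The $\cO$-torsion of $uM$ is finite. So for large $q$ the $\cO$-module $uM\cap W_q$ is free of rank $r$. It contains $uW_q$ and $u^qU_q$. Taking limits of bases, we get an $\cO$-submodule $E\subseteq W$ with $r$ generators which contains $uW$ and $Y(U)$. By the minimality of $r$, the rank of $uW$ is at least $r$. Hence $E$ is free. It follows that $Y(U)$ is infinite and that $Y$ kills $U^x$.

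Suppose that $\beta(U',V')\subseteq W^H$ for open submodules $U'$, $V'$ and an open subgroup $H$. We may assume that $H$ acts trivially on $V/V'$. Since $H$ contains a non-trivial power of $x$, we have $W^H\cap E=0$. Put $K=U'\cap\ker Y$. For $w\in K$ and $g\in H$ we get
\[
Y(gw)=g\beta(w,g^{-1}y-y)\in W^H\cap E=0 .
\]
So $K$ is $H$-invariant and has finitely many $G$-translates. It has infinite index in $U'$ and contains $(U')^T$. Thus the elements of $U'$ fixed by conjugates of $T$ form a nowhere dense set. The elements fixed by conjugates of the $T_j$ with $j\in S\smallsetminus\{i\}$ form a closed set, which is therefore all of $U'$. This contradicts the minimality of $S$.
\end{proof}

\subsection{A large abelian subgroup}
For procyclic covers, the sparseness of degrees in the Zassenhaus filtration is used in \cite{BCEL}. Here we combine it with Lemma~\ref{l:fix}.

\begin{lemma}\label{l:large}
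There is a member $T$ of the cover such that $T^q$ is not finitely generated for any power $q$ of $p$.
\end{lemma}

\begin{proof}
Otherwise there is a power $q$ for which all $T_i^q$ are finitely generated. Say that $g$ has degree $n$ if $g\in G_n\smallsetminus G_{n+1}$. The exponent of $G/G_n$ is at most $pn$, so the elements of the groups $T_i^q$ have only $O(\log n)$ degrees below $n$. Hence there are $\delta>0$ and an infinite set $J$ of integers $j$ such that none of these degrees lies in $[qj,(1+\delta)qj]$. Every $q$-th power is conjugate into some $T_i^q$. Therefore
\[
y^q\in G_l\quad\text{for all $j\in J$ and $y\in G_j$, where } l=\lceil(1+\delta)qj\rceil .
\]
Shrinking $J$, we find a member $T$ of the cover such that $X(T)\cap G_j$ has measure at least $1/m$ in $G_j$ for all $j\in J$. Put $e(n)=\log_p|G:TG_n|$.

Let $j\in J$ and $n\geq l$. By Lemma~\ref{l:fix}, some $y\in T\cap G_j$ fixes at most $mp^{e(j)}$ points of $G/TG_{n+l}$. The subset $G_nT/TG_{n+l}$ is a vector space of dimension $e(n+l)-e(n)$. The element $y$ acts linearly on it, and $y^q$ acts trivially. Counting Jordan blocks gives
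\[
e(n+l)-e(n)\leq q\,(e(j)+\log_pm).
\]
Thus $\kappa=\limsup_n e(n)/n$ is at most $(e(j)+\log_pm)/((1+\delta)j)$. In particular $\kappa$ is finite. Letting $j\to\infty$ in $J$ gives $\kappa\leq\kappa/(1+\delta)$, so $\kappa=0$.

Consequently, for every $r$ there is $n\geq r$ with $G_n\leq TG_{n+r}$. Then $T$ centralizes $G_n/G_{n+r}$, and so does its normal closure $H$, which is open. Hence $I^{|G:H|}$ kills $G_n/G_{n+r}$. For $r>|G:H|$ this contradicts \eqref{e:loewy}.
\end{proof}

The next argument rests on the fact that a formal subgroup of a formal torus comes from a quotient of its character group; compare the rigidity theorem of Chai \cite{Chai}. We give a direct proof of what is needed.

\begin{prop}\label{p:relation}
Let $\beta$ be as in Proposition~\ref{p:beta}. Then some $x\in G$ of infinite order satisfies conditions \textup{(i)} and \textup{(ii)} of Theorem~\ref{t:linear}.
\end{prop}

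\begin{proof}
Take $T$ as in Lemma~\ref{l:large}, and let $M$ be one of $U$, $V$, $W$. By (C1), the image $A_M$ of $\F_p[[T]]$ in $\operatorname{End}(M/M^T)$ is finite over a power series ring in one variable. It thus has finitely many non-maximal primes, and the corresponding quotients are orders in local fields. So there are a finite field $k$ and a finite set $\mathcal A$ of continuous $k$-algebra maps $\alpha\colon k[[T]]\to k[[s]]$, containing the augmentation, such that a power of $\bigcap_{\alpha}\ker\alpha$ kills $k\otimes(U\oplus V\oplus W)$.

Call $\alpha$ \emph{large} if the group $\alpha(T)$ is not finitely generated. As $G$ is faithful on $U$, the elements of $T$ on which all $\alpha$ are trivial have bounded order. By the choice of $T$, some $\alpha$ is large. Let $T_0\leq T$ be the common kernel of the $\alpha$ that are not large. If $\alpha$ is large, then $\alpha(T_0)$ is torsion-free and not finitely generated, so it is an infinite product of copies of $\Z_p$. By avoiding finitely many subgroups of infinite index, we can choose first $x$ and then $t$ in $T_0$ so that $\alpha(x)$ and $\alpha(t)$ are $\Z_p$-independent for all large $\alpha$.

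Put $\Gamma=\langle x,t\rangle\simeq\Z_p^2$ and $B=k[[\Gamma]]$. Let $J$ be the annihilator of $k\otimes(U\oplus V\oplus W)$ in $B$. Every prime containing $J$ is either maximal or equal to $B\cap\ker\alpha$ for a large $\alpha$. In particular, $B/J$ is finite over $k[[u]]$.

The ring $B\hot B=k[[\Gamma\times\Gamma]]$ acts on bilinear maps. Let $\mathfrak a$ be the annihilator of $\beta$, and let $\Delta\colon B\to B\hot B$ be induced by the diagonal of $\Gamma$. Then $\mathfrak a$ contains $J\otimes1$ and $1\otimes J$. By equivariance it also contains $\Delta(J)$. We claim that
\begin{equation}\label{e:dim}
\dim\,(B\hot B)/\mathfrak a\leq1 .
\end{equation}

Suppose that a prime $\mathfrak P\supseteq\mathfrak a$ has a quotient of dimension at least $2$. Let $\fp_1$, $\fp_2$, $\fp_3$ be its preimages in $B$ under the two inclusions and under $\Delta$. All three contain $J$, and neither $\fp_1$ nor $\fp_2$ is maximal. The ring $(B/\fp_1)\hot(B/\fp_2)$ has dimension $2$ and embeds in $k[[s_1,s_2]]$, so it is a domain. Hence $\mathfrak P=\fp_1\hot B+B\hot\fp_2$. Applying the augmentation in either factor gives $\fp_3\subseteq\fp_1\cap\fp_2$. By dimension, the three primes coincide. Call this prime $\fp$; then
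\[
\Delta(\fp)\subseteq\fp\hot B+B\hot\fp .
\]
View $B$ as the dual of the space of locally constant functions $\Gamma\to k$. The last inclusion says that the functions annihilated by $\fp$ form a subalgebra. This subalgebra contains the constants. It separates points, because $\Gamma$ embeds in $B/\fp$. So it consists of all locally constant functions, and $\fp=0$. This is impossible, as $\dim B/\fp=1$. Thus \eqref{e:dim} holds.

The ring in \eqref{e:dim} is finite over $k[[u_1,u_2]]$. Hence a non-zero element of $k[[u_1,u_2]]$ kills $\beta$. Expanding it in a basis of $k$ over $\F_p$, we obtain a non-zero $f\in\F_p[[u_1,u_2]]$ with $f\beta=0$.

Finally, let $M$ again be one of $U$, $V$, $W$. Then $uM$ is a finitely generated $A_M$-module. In the localization of $A_M$ at a non-maximal prime, $u$ is a unit or is nilpotent. So $u^qM/u^{q+1}M$ is finite for large $q$, and $u^qM$ is finitely generated over $\cO$. Increasing $q$ makes it free. Take $q$ to be a power of $p$ and replace $x$ by $x^q$. Then (i) holds, and (ii) persists because $f^q=f(u_1^q,u_2^q)$.
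\end{proof}

\subsection{Just infinite groups}\label{ss:hji}

\begin{theorem}\label{t:ji}
A just infinite pro-$p$ group $G$ with finite NAC is either virtually abelian or commensurable with an admissible product.
\end{theorem}

\begin{proof}
Assume that $G$ is not virtually abelian. By the theorem of Wilson and Grigorchuk \cite{Gri,Wil}, either $G$ is a branch group, or it has an open normal subgroup which is a finite direct power of a hereditarily just infinite group. A branch group has open normal subgroups as in Lemma~\ref{l:prod} with $k$ arbitrarily large, so the first case does not occur. We may thus assume that $G$ is hereditarily just infinite.

If $G$ is $p$-adic analytic, then it is linear over $\Q_p$ (see \cite[Ch.~7--8]{DDMS}). Otherwise it is linear over $\F_p((s))$, by Propositions~\ref{p:beta} and~\ref{p:relation} and Theorem~\ref{t:linear}. In both cases Proposition~\ref{p:linear}(b) applies.
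\end{proof}

\section{The general case}

We recall some properties of an open subgroup $S$ of an admissible product $\Pi$. It has trivial centralizer in $\Pi$. Open subgroups of the factors are just infinite and non-abelian \cite{Riehm}. Hence $S$ has finite abelianization, and a normal subgroup of $S$ meeting every factor non-trivially is open. By \cite[Cor.~0.3]{Pink}, each automorphism of $S$ extends uniquely to $\Pi$. The extension permutes the factors, and on each factor it is an isomorphism of algebraic groups over an isomorphism of local fields.

Call an element of $\Pi$ \emph{regular} if its centralizer in the algebraic group is a maximal torus. The regular elements are open and dense in $\Pi$ and in every maximal torus.

\subsection{Two reductions}
For a pro-$p$ group $G$, let $\Rad(G)$ be the intersection of all normal subgroups $L$ such that $G/L$ is just infinite and not virtually abelian. If there are none, put $\Rad(G)=G$.

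\begin{lemma}\label{l:rad}
If $G$ has finite NAC, then $G/\Rad(G)$ is commensurable with an admissible product.
\end{lemma}

\begin{proof}
Let $L_1,\dots,L_k$ be subgroups as above, none of which contains the intersection of the preceding ones. Then $G/\bigcap_jL_j$ is open in $\prod_jG/L_j$. By Lemma~\ref{l:prod}, $k$ is bounded. For maximal $k$ we have $\bigcap_jL_j=\Rad(G)$, and Theorem~\ref{t:ji} applies.
\end{proof}

Call an abelian subgroup $T$ \emph{essential} if $X(T)\cap N$ has non-empty interior for every open normal subgroup $N$. If the conjugates of finitely many abelian subgroups cover the group, then the conjugates of the essential ones cover an open subgroup. Essential subgroups have essential images in all quotients. In a virtually abelian group they are open.

\begin{lemma}\label{l:core}
Let $R$ be a pro-$p$ group with finite NAC which is not virtually abelian. Then $R$ has a characteristic subgroup $K$ with finite NAC such that $R/K$ is virtually abelian and $K/\Rad(K)$ is infinite.
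\end{lemma}

\begin{proof}
Let $R_0$ be the subgroup generated by all essential subgroups. It is open and characteristic. Put $K=[R_0,R_0]$. This group is infinite, since $R$ is not virtually abelian. If $T$ belongs to a cover of $R_0$, then $X(T)\subseteq TK$, so $TK$ is open. The conjugates of $T$ thus form finitely many $K$-classes, and $K$ has finite NAC.

Let $L$ be open in $K$ and normal in $R$. We show that $K/[L,L]$ is finite. For this we factor out $[L,L]$ and assume that $L$ is abelian. As $K/L$ is finite, there is an open subgroup $H\geq L$ of $R$ with $H/L$ abelian. Let $T_1,\dots,T_n$ be a cover of $H$. Each $T_iL$ is open and normal in $H$, and so it centralizes all $H$-conjugates of $T_i\cap L$. Therefore $\bigcap_iT_iL$ centralizes $L$. It contains $L$ and lies in $T_1L$, so it is abelian.

Hence $R$ is now virtually abelian, and its essential subgroups are open. Being generated by open abelian subgroups, $R_0$ is generated by finitely many of them, so it has an open centre. By Schur's theorem $K$ is finite, as required.

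Returning to the original group, we see that all open subgroups of $K$ have finite abelianization. So $K$ is finitely generated, and it has a just infinite quotient. That quotient is not virtually abelian.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The converse statement is Proposition~\ref{p:linear}(a). Let $G$ have finite NAC, and put $R=\Rad(G)$. By Lemma~\ref{l:rad} there is an open normal subgroup $G_1\geq R$ such that $\bar G=G_1/R$ is open in an admissible product. By a \emph{torus} of $\bar G$ we mean its intersection with a maximal torus.

\smallskip\noindent
\textbf{Step 1: a cover of $R$.}
Let $T_1,\dots,T_m$ be a cover of $G_1$. Each image $\bar T_i$ contains a regular element in the interior of $X(\bar T_i)$, and so it lies in a unique torus $C_i$. The regular elements of $C_i\cap X(\bar T_i)$ lie in the conjugates of $\bar T_i$ under the normalizer of $C_i$. That normalizer contains $C_i$ with finite index. Hence $\bar T_i$ is open in $C_i$.

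Fix a torus $C$. By Baire's theorem there is $x\in G_1$ with $\bar x\in C$ such that $\bar x^q$ is regular for all powers $q$ of $p$. Let $\cT$ be the set of $G_1$-conjugates of the $T_i$ whose images lie in $C$. These images are open in $C$. The set $\cT$ is a finite union of $R$-conjugacy classes, because $T_iR$ has finite index in the preimage of the normalizer of $C_i$.

The union of the members of $\cT$ is therefore closed. It contains every coset $x^qR$, since the centralizer of $\bar x^q$ is $C$. Letting $q\to\infty$, we see that it contains $R$. In particular, $R$ has finite NAC. Since an open subgroup of $C$ meets every factor non-trivially, we also obtain:
\begin{itemize}
\item[$(*)$] a normal subgroup of $G$ is open if it contains an open subgroup of $R$ and an open subgroup of some $T\in\cT$.
\end{itemize}

\smallskip\noindent
\textbf{Step 2: $R$ is virtually abelian.}
Suppose not, and take $K\leq R$ as in Lemma~\ref{l:core}. By Lemma~\ref{l:rad}, $K/\Rad(K)$ has a characteristic open subgroup $S$ which is open in a non-trivial admissible product $\Pi$. The group $G$ acts on $S$, and hence on $\Pi$. Let $G_2$ be the closed normal subgroup of those elements which induce inner automorphisms of $\Pi$. It contains an open subgroup of $K$.

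Choose $r\in K$ close to $1$ whose image $(r_j)$ in $\Pi$ has all its components of infinite order. Then $r$ lies in some $T\in\cT$ such that $T\cap R$ is essential in $R$. So $(T\cap R)K$ is open in $R$.

A subgroup of finite index in $T$ preserves each factor of $\Pi$. The automorphisms which it induces on the $j$-th local field fix the coefficients of the characteristic polynomial of $\operatorname{Ad}(r_j)$. These automorphisms form a finite group. This is clear in characteristic $0$. In characteristic $p$ one of the coefficients is transcendental over $\F_p$, as $r_j$ has infinite order, and it generates a closed subfield of finite codegree. The groups of outer algebraic automorphisms of the factors are finite too. Thus $G_2$ contains an open subgroup of $T$. It then contains an open subgroup of $R$, and by $(*)$ it is open.

It follows that $G/C_G(S)$ contains $S$ as an open subgroup. So it has a just infinite quotient which is not virtually abelian. The image of $R$ in this quotient is open, contrary to the definition of $R$.

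\smallskip\noindent
\textbf{Step 3: conclusion.}
Choose $T\in\cT$ with $T\cap R$ essential in $R$. By Step 2, $T\cap R$ is open in $R$. It therefore contains a subgroup $R_1$ which is open in $R$ and normal in $G$. The normal subgroup $C_G(R_1)$ contains $T$, so it is open by $(*)$. Choose an open subgroup $H\leq G_1\cap C_G(R_1)$ with $H\cap R\leq R_1$. Then $H\cap R$ is central in $H$. The quotient $H/(H\cap R)$ is open in $\bar G$ and has trivial centre. Hence $\Zen(H)=H\cap R$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:iff}]
All open subgroups of $G$ have trivial centre, so this is immediate from Theorem~\ref{t:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:NP}]
Let $A$ be the ambient group and $G$ the open pro-$p$ subgroup. We may assume that $G$ is normal and that $T\leq G$. Then $G$ has finite NAC.

Suppose that $G/\Rad(G)$ is infinite. It has a characteristic open subgroup $S$ which is open in a non-trivial admissible product $\Pi$. The $A$-conjugates of one abelian subgroup cover $S$, so $A$ acts transitively on the maximal tori of $\Pi$. This is impossible: automorphisms of $\Pi$ preserve the class of tori that split over unramified extensions, whereas each division algebra has both unramified and totally ramified maximal subfields.

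Thus $G=\Rad(G)$, and $G$ is virtually abelian by Step 2 above. An open abelian normal subgroup of $A$ is then covered by finitely many conjugates of $T$. Hence $T$ is open.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCEL} Y.~Barnea, R.~Camina, M.~Ershov and M.~L.~Lewis, \emph{On groups that can be covered by conjugates of finitely many cyclic or procyclic subgroups}, arXiv:2210.15746.

\bibitem{BJL} S.~B\"oge, M.~Jarden and A.~Lubotzky, \emph{Sliceable groups and towers of fields}, J. Group Theory \textbf{19} (2016).

\bibitem{BT} F.~Bruhat and J.~Tits, \emph{Groupes alg\'ebriques sur un corps local. Chapitre III}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{34} (1987), 671--698.

\bibitem{Chai} C.-L.~Chai, \emph{A rigidity result for $p$-divisible formal groups}, Asian J. Math. \textbf{12} (2008), 193--202.

\bibitem{DDMS} J.~D.~Dixon, M.~P.~F.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

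\bibitem{Gri} R.~I.~Grigorchuk, \emph{Just infinite branch groups}, in: New horizons in pro-$p$ groups, Progr. Math. \textbf{184}, Birkh\"auser, 2000, 121--179.

\bibitem{Pink} R.~Pink, \emph{Compact subgroups of linear algebraic groups}, J. Algebra \textbf{206} (1998), 438--504.

\bibitem{Praeger} C.~E.~Praeger, \emph{Kronecker classes of fields and covering subgroups of finite groups}, J. Austral. Math. Soc. Ser. A \textbf{57} (1994), 17--34.

\bibitem{Riehm} C.~Riehm, \emph{The congruence subgroup problem over local fields}, Amer. J. Math. \textbf{92} (1970), 771--778.

\bibitem{Wil} J.~S.~Wilson, \emph{On just infinite abstract and profinite groups}, in: New horizons in pro-$p$ groups, Progr. Math. \textbf{184}, Birkh\"auser, 2000, 181--203.

\end{thebibliography}

\end{document}
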